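\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,times,stmaryrd,bbm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem~\ref{thm:action}}
\newtheorem*{thmb}{Theorem~\ref{thm:inv}}
\newtheorem*{thmc}{Theorem~\ref{thm:euler}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
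\newcommand{\cV}{\mathcal{V}}
\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\br}{\boldsymbol{\rho}}
\newcommand{\un}{\mathbbm{1}}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\hh}{\llbracket\hbar\rrbracket}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Mod}{Mod}

\title{A categorification of the Gukov--Manolescu series of fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the rings that categorify the Verma modules for quantum $\mathfrak{sl}_2$ from the annulus to surfaces of any genus, and we construct an action of the mapping class group on their derived categories. The Hochschild homology of the monodromy is a triply graded invariant of fibered knots. Its Euler characteristic is the Gukov--Manolescu series, normalized to have constant term $1$.
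\end{abstract}
\maketitle
{\hypersetup{hidelinks}\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}\label{sec:intro}

Webster's categorification of tensor products of integrable representations~\cite{We} produces knot homologies that lift the colored Jones polynomials. Naisse and Vaz~\cite{NV1} went beyond the integrable case by categorifying the Verma modules for quantum $\mathfrak{sl}_2$. Their construction was later extended to all symmetrizable types~\cite{NV2} and, by Dupont and Naisse, to tensor products~\cite{DN}.

\medskip

The knot invariant attached to Verma modules is the two-variable series $F_K$ of Gukov and Manolescu~\cite{GM,P1}. It is the version for knot complements of the invariant $\widehat Z$ of~\cite{GPPV}, which was proposed as a route to the categorification of quantum invariants of 3-manifolds. One therefore wants a knot homology whose Euler characteristic is $F_K$. With this aim Guicardi~\cite{Gu} has constructed braiding functors on the categories of~\cite{DN}, and has announced a sequel on knots. To our knowledge no such homology has been constructed so far.

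\medskip

In this paper we construct one for all fibered knots. We do not start from a knot diagram. We attach a category of Verma type to the fiber surface, let the mapping class group act on it, and take the trace of the monodromy.

\subsection{Sketch of the construction}

\subsubsection{The Gukov--Manolescu series}

Let $J_N(K)$ be the Jones polynomial of a knot $K\subset S^3$ colored by the representation of dimension $N+1$, with zero framing and with value $1$ on the unknot. We write $q=A^2$, where $A$ is the variable of the Kauffman bracket, and $q^2=e^\hbar$. By Rozansky's theorem~\cite{Ro} there is a unique series $R_K(x)=\sum_{j\ge0}R_j(x)\hbar^j$, whose coefficients are rational functions regular at $x=1$, such that
\begin{equation}\label{eq:MMR}
J_N(K)=R_K(q^{2N+2})\qquad\text{in $\bQ\hh$, for all $N\geq 0$.}
\end{equation}
This is the Melvin--Morton--Rozansky expansion. The series $F_K$, when it exists, is the series in $x$ with Laurent polynomial coefficients in $q$ that equals $(x^{1/2}-x^{-1/2})R_K(x)$ once each $R_j$ is expanded at $x=0$. We use this one-sided form, as in~\cite{P2}. Up to the convention for mirror images, the variable called $q$ in~\cite{GM} is our $q^2$.

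\subsubsection{The algebras}

We work over the field $\Bbbk$ with two elements. Let $\Sigma$ be an oriented surface of genus $g$ with connected boundary, and let $Z$ be a system of $2g$ arcs cutting it into a disc. For each $m\ge0$ we define an algebra $\cA_m(Z)$. It is generated by symmetric functions in $m$ variables, which are distributed over the arcs, and by Demazure operators that move one variable along $\partial\Sigma$ from an arc to the next. The same definition for the annulus, cut along one arc, gives the ring $\Omega_m$ that categorifies the $m$-th weight space of the Verma module in~\cite{NV1}. In higher genus the quantum grading and the highest weight grading combine into a grading by a Heisenberg extension of $H_1(\Sigma)$. We write $\cD_m(Z)$ for the category of perfect graded dg-modules over $\cA_m(Z)$.

\subsubsection{The categorical action of the mapping class group}

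Sliding an arc over another amounts to doubling the second arc and joining one of the two copies to the first. Both operations have an algebraic counterpart, and together they give a derived equivalence. Let $\Mod(\Sigma)$ be the mapping class group relative to the boundary.

\begin{thma}
The slide equivalences define an action of $\Mod(\Sigma)$ on $\cD_m(Z)$, up to isomorphism, by invertible dg-bimodules $\cB_\phi$.
\end{thma}

The induced action on the Grothendieck group is the action on a weight space of a Verma module over the stated skein algebra of $\Sigma$ (Proposition~\ref{prop:K0}).

\subsubsection{The homology of a fibered knot}

For a fibered knot $K$ of genus $g$, with fiber $\Sigma$ and monodromy $\phi$, we put
\[
\cH(K)=\bigoplus_{m\ge0}\cH_m(K),\qquad \cH_m(K)=\HH(\cA_m(Z),\cB_\phi).
\]
Because $1-\phi_*$ is invertible on $H_1(\Sigma)$, the Heisenberg grading collapses to a quantum $\bZ$-grading and a homological $\bZ$-grading.

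\begin{thmb}
The triply graded space $\cH(K)=\bigoplus\cH_m^{i,j}(K)$ is an invariant of the oriented knot $K$. Each $\cH_m(K)$ is finitely generated over the ring of symmetric polynomials in $m$ variables. The Euler characteristic
\[
\chi_K(x,q)=\sum_{m,i,j}(-1)^jq^ix^m\dim\cH_m^{i,j}(K)
\]
lies in $1+x\,\bZ[q^{\pm1}]\llbracket x\rrbracket$.
\end{thmb}

\begin{thmc}
For every fibered knot $K\subset S^3$ we have $R_K(x)=c_K\,x^g\chi_K(x,q)$, where $c_K\in\bQ\hh$ does not depend on $x$ and is determined by the condition $R_K(q^2)=1$.
\end{thmc}

Thus $\cH(K)$ determines all colored Jones polynomials of $K$, and
\[
F_K=c_K\,(x^{1/2}-x^{-1/2})\,x^g\,\chi_K(x,q)
\]
whenever $F_K$ exists. For closures of homogeneous braids and for fibered knots with at most twelve crossings, $F_K$ exists and its leading coefficient is a monomial~\cite{P2,OSSS}. For these knots $c_K$ only accounts for an overall grading shift.

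\medskip

We do not prove here that $c_K$ is a monomial for every fibered knot. We also do not construct differentials from $\cH(K)$ to the colored Khovanov homologies, which the differentials $d_n$ of~\cite{NV1} lead one to expect. The restriction to characteristic two spares us all signs.

\subsection{Related work}

The use of strands moving along an arc diagram, with a noncommutative grading, comes from the bordered Floer homology of Lipshitz, Ozsv\'ath and Thurston~\cite{LOT1} (see also~\cite{MR}). They show in~\cite{LOT2} that the Hochschild homology of the monodromy bimodule is knot Floer homology. That theory categorifies the exterior powers of $H_1(\Sigma)$, and ours categorifies a deformation of the symmetric powers. The algebra $\cA_1(Z)$ is a polynomial extension of their one-strand algebra, for which mapping class group actions are known~\cite{LOT2,HKK}. NilHecke relations among strands appear in the Fukaya categories of~\cite{ADLSZ}, and their description by conditions on poles goes back to~\cite{KK}.

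\medskip

Linear representations of $\Mod(\Sigma)$ with Heisenberg coefficients were studied in~\cite{BPS,DM}. Series that count flow loops in fibered knot complements were introduced in~\cite{CEL} and~\cite{P3}. Park~\cite{P3} conjectures that his count gives $F_K$, and proves it for homogeneous braids. Theorem~\ref{thm:euler} is a trace formula in the same spirit. Its proof uses a form of parabolic induction for skein algebras (compare~\cite{JLSS}) and MacMahon's master theorem (compare~\cite{HL}).

\section{Arc diagrams and slides}\label{sec:arcs}

\subsection{Arc diagrams}\label{ssec:arcdiag}

An \emph{arc diagram} $Z$ is a partition of a finite totally ordered set $I$ into pairs, called \emph{arcs}. We write $i+1$ for the successor of $i$, and $e_i$ for the basis vectors of $\bZ^I$. Let $\mu\colon\bZ^I\to\bZ^Z$ be the projection, and put
\[
H=\ker\mu,\qquad \eta_i=e_{i+1}-e_i,\qquad \omega(n,n')=\sum_{i<j}(n_in'_j-n_jn'_i).
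\]
We write $n\le n'$ if $n'-n\in\sum_i\bN\eta_i$. Note that $\omega(\eta_i,n)=-n_i-n_{i+1}$. Objects attached to diagrams $Z^+$ and $Z'$ carry the same decoration, as in $I^+$ or $H'$. We use three operations.

\begin{itemize}
\item \emph{Doubling.} Let $a$ be an arc with endpoints $a^+$ and $a^-$, in either order. The diagram $Z^+$ has two arcs $a_1,a_2$ in place of $a$. The point $a^+$ is replaced by consecutive points $a_2^+<a_1^+$, and $a^-$ by consecutive points $a_1^-<a_2^-$. A bar denotes the projection from $Z^+$ to $Z$.
\item \emph{Joining.} Let $\alpha<\beta$ be consecutive points on different arcs. We delete them and pair the two remaining endpoints of these arcs into a new arc $c$.
\item \emph{Sliding.} Suppose that an endpoint of $b$ is adjacent to an endpoint of $a\neq b$. Call the endpoint of $a$ $a^+$ if it is the smaller of the two, and $a^-$ otherwise. After doubling $a$, the endpoint of $b$ is adjacent to an endpoint of $a_1$. Call these two points $\alpha<\beta$ and join them. The resulting diagram $Z'$ is obtained by \emph{sliding $b$ over $a$}.
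\end{itemize}

\subsection{Cut systems}

Let $\Sigma$ be a compact oriented surface of genus $g\geq1$ with connected boundary. Fix $*\in\partial\Sigma$, and call the oriented line $\partial\Sigma\setminus\{*\}$ the \emph{edge}. A \emph{cut system} is an isotopy class of $2g$ disjoint arcs, with endpoints on the edge, that cut $\Sigma$ into a disc. It defines an arc diagram in which consecutive points lie on different arcs. We identify $H$ with $H_1(\Sigma)$ by sending $e_j-e_i$ to the arc from $i$ to $j$, closed up along the edge. Slides act on cut systems in the usual way.

We single out two kinds of closed sequences of slides.

\begin{itemize}
\item Suppose that the endpoints of some of the arcs are divided into \emph{blocks} of consecutive points, and that these arcs form a tree with the blocks as vertices. A slide involving two points of one block moves one of them to another block, and the result is again a tree. A \emph{tree loop} is a sequence of such slides that returns to the same cut system with the same blocks.
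\item A \emph{commutation loop} compares the two orders in which one can slide an endpoint of $b$ over $a$ and a different endpoint of $b'$ over $a'$, where $\{a,a'\}\cap\{b,b'\}=\emptyset$.
\end{itemize}

The union of a cut system with the edge is a spine of $\Sigma$. So cut systems are the marked linear chord diagrams of Bene~\cite{Be}, and slides are his chord slides. He proves that the groupoid with one morphism between any two such diagrams is generated by slides, subject to five families of relations. The involutivity, triangle, left pentagon and right pentagon relations are tree loops on two or three arcs. The commutativity relation is a commutation loop. We use his result in the following form.

\begin{thm}[Bene]\label{thm:bene}
The graph of cut systems and slides is connected. It becomes simply connected when discs are attached along all tree loops and all commutation loops.
\end{thm}

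\section{The algebras $\cA_m(Z)$}\label{sec:alg}

We fix $m\ge0$ and drop it from the notation until \S\ref{sec:knots}.

\subsection{Rings of symmetric functions}

Let $R=\Bbbk[u_1,\dots,u_m]$, with fraction field $\bK$, and let $\Lambda=R^{S_m}$. For a finite set $J$, let $\Lambda[J]$ be the ring of $S_m$-equivariant maps $J^m\to R$. We think of $\bj\in J^m$ as placing $m$ particles on $J$, with the $r$-th particle carrying the variable $u_r$. We have
\[
\Lambda[J]=\bigoplus_{n\in\bN^J,\ |n|=m}\Lambda_n,
\]
where $\Lambda_n$ is the tensor product over $j\in J$ of the rings of symmetric polynomials in $n_j$ variables. We write $1_n$ for the unit of $\Lambda_n$. The ring $\Lambda[J]$ is free over $\Lambda$, and $\Lambda[J]\otimes_\Lambda\bK=\bK^{J^m}$. So its $\Lambda$-linear endomorphisms are equivariant matrices over $\bK$. An example is the Demazure operator
\[
(X^d_{i\to j}f)(\bj)=\sum_{r:\,j_r=j}\frac{u_r^d\ f(j_1,\dots,j_{r-1},i,j_{r+1},\dots,j_m)}{\prod_{s\ne r,\ j_s=j}(u_r+u_s)},
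\]
defined for $i\ne j$ in $J$ and $d\geq0$. It moves one particle from $i$ to $j$.

\begin{lem}\label{lem:koszul}
For $m>0$ the complex $(\Lambda[\{\alpha,\beta\}],X^0_{\alpha\to\beta})$ is exact. The homology of the complex $(\Lambda[\{\alpha,\alpha',\beta\}],X^0_{\alpha\to\beta}+X^0_{\alpha'\to\beta})$ is the subring $\Lambda$ of $\Lambda[\{\alpha,\alpha'\}]$.
\end{lem}

\begin{proof}
Let $W=\Bbbk[u]$. The symmetric polynomials in $k$ variables form the divided power $\Gamma^kW$, and multiplication by the Vandermonde determinant identifies them with $\bigwedge^kW$. Make this identification for the variables at $\beta$. The two complexes become the degree $m$ parts of the Koszul complexes $\Gamma(W')\otimes\bigwedge W$ of the sum maps $W'\to W$, for $W'=W$ and $W'=W\oplus W$. The homology of such a complex is the divided power algebra of the kernel.
\end{proof}

\subsection{Definition and basis}

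Let $Z$ be an arc diagram and put $\cV=\Lambda[I]$. An \emph{interval} is a pair $(i,j)$ in $I$ with $i\le j$. The crossing number of two intervals is
\[
\kappa\bigl((i,j),(i',j')\bigr)=\un(i<i',\ j\ge j')+\un(i'<i,\ j'\ge j),
\]
where $\un(\cdot)$ is $1$ if the condition holds and $0$ otherwise. In particular
\begin{equation}\label{eq:rest}
\kappa\bigl((k,k),(i,j)\bigr)=\un(j\ge k)-\un(i\ge k).
\end{equation}
A \emph{strand} is either a \emph{chord}, that is an interval with $i<j$, or an arc. Let $B$ be the set of strands. A chord \emph{covers} itself, and an arc $a$ covers the two intervals $(k,k)$ with $k\in a$. For $\br\in B^m$ let $\brak{\br}$ be the matrix whose $(\bj,\bi)$ entry is
\[
\prod_{r<s}(u_r+u_s)^{-\kappa((i_r,j_r),(i_s,j_s))}
\]
if $\rho_r$ covers $(i_r,j_r)$ for all $r$, and is $0$ otherwise. The expression~\eqref{eq:rest} is additive under concatenation of intervals. Hence a product of two such matrices is a multiple of a third.

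\begin{defn}
The algebra $\cA(Z)$ consists of the equivariant matrices $\sum_{\br}c_{\br}\brak{\br}$, with $c_{\br}\in\bK$, that map $\cV$ into $\cV$.
\end{defn}

It contains $\Lambda[Z]$, acting by multiplication, and the operators $X_i^d=X^d_{i\to i+1}$.

Choose real numbers $\ell_i$ that increase with $i\in I$. Give the chord $(i,j)$ the weight $(\ell_j-\ell_i)^2$, give arcs the weight $0$, and let $w(\br)$ be the sum of the weights. Filter $\cA(Z)$ by the largest $w(\br)$ for which $c_{\br}\ne0$.

\begin{prop}\label{prop:basis}
Taking the coefficients of largest weight gives an isomorphism $\gr\cA(Z)\cong\Lambda[B]$ of $\Lambda$-modules. The algebra $\cA(Z)$ is generated by $\Lambda[Z]$ and the $X_i^d$.
\end{prop}

\begin{proof}
We first show that leading coefficients are polynomials. Let $T\in\cA(Z)$ and let $\mathfrak p\subset R$ be a prime of height one. Two tuples in $I^m$ are separated modulo $\mathfrak p$ by elements of $\cV$, unless $\mathfrak p=(u_r+u_s)$ and they differ by the transposition $(r\,s)$. So for other primes the ring $R_{\mathfrak p}\cV$ contains the characteristic function of every tuple, and $T$ is regular at $\mathfrak p$. For $\mathfrak p=(u_r+u_s)$ it contains the characteristic function of $\{\bi,(r\,s)\bi\}$, and $u_r+u_s$ times that of $\bi$. Therefore:
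\begin{itemize}
\item $T(\bj,\bi)$ has at most a simple pole at $\mathfrak p$, and has no pole if $i_r=i_s$;
\item $T(\bj,\bi)+T(\bj,(r\,s)\bi)$ has no pole at $\mathfrak p$.
\end{itemize}
Let $\br$ have maximal weight in $T$, and choose $\bi,\bj$ covered by it. If the $r$-th and $s$-th intervals cross, or if $i_r=i_s$, then $c_{\br}$ is regular at $\mathfrak p$ by the first point. Otherwise we may assume $i_r<i_s$ and $j_r<j_s$. Exchanging $i_r$ and $i_s$ then either fails to give intervals or raises the weight by $2(\ell_{j_s}-\ell_{j_r})(\ell_{i_s}-\ell_{i_r})$. So $T(\bj,(r\,s)\bi)=0$, and $c_{\br}$ is regular by the second point.

\smallskip

We now realize every leading coefficient by products of generators. For a chord $\rho=(i,j)$ put $X_\rho^d=X^0_{j-1}\cdots X^0_{i+1}X^d_i$. Given $\br$, start with the idempotent of $\Lambda[Z]$ at its source. Then apply one operator $X_\rho^d$ for each of its chords, with arbitrary exponents $d$. Take the chords in order of decreasing starting point, and longest first when the starting points agree.

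In a term of this product, the steps of one chord may be made by several particles. A particle that takes part in a chord has started no lower than that chord, because of the order chosen. Suppose its path contains $[k,k']$, with $k<k'$. Then the chord in which it steps into $k'$ contains $[k,k']$, and different particles give different chords. So at most as many paths as chords contain $[k,k']$. The weight is a positive linear combination of these counts. Hence the term has smaller weight than $\br$, unless its paths are exactly the chords of $\br$.

In that case each chord is traversed by a single particle, which takes part in no other chord. Indeed, a second particle in the first chord would start too high, and prolonging the first chord would give too long a path. One then proceeds by induction. The factors collected along the way are those of $\brak{\br}$, together with one factor $(u_r+u_s)^{-1}$ for each pair of equal chords. Summing over the ways of assigning particles to equal chords gives a product of Schur polynomials, one for each set of equal chords, and all such products occur. They generate the corresponding summand of $\Lambda[B]$ over $\Lambda[Z]$.
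\end{proof}

\begin{exe}
Let $Z$ consist of one arc, so that it describes the annulus. The operators $X_1^d$ commute and square to zero, and those with $d<m$ span the others over $\Lambda$. By Proposition~\ref{prop:basis} the rank of $\cA(Z)$ is $2^m$. So $\cA(Z)=\Lambda\otimes\bigwedge(X_1^0,\dots,X_1^{m-1})$. This is the ring $\Omega_m$ of~\cite{NV1}, with coefficients in $\Bbbk$.
\end{exe}

\subsection{Gradings and categories of modules}\label{ssec:grad}

Let $\widehat G$ be the group of symbols $z^nq^it^j$, with $n\in\bZ^I$, with $q$ and $t$ central, and with
\[
z^nz^{n'}=q^{\omega(n,n')}z^{n+n'}.
\]
We extend $\mu$ to $\widehat G$ and call its kernel $G$. This is a central extension of $H$. A polynomial $f\in\Lambda_n\subset\cV$ of degree $d$ is given the degree
\[
\deg f=z^n\,q^{2d+\sum_i\binom{n_i}{2}}.
\]
The operator $X_i^d$ changes the exponent of $q$ by $2d+1-n_i-n_{i+1}$. So it multiplies degrees on the left by $z^{\eta_i}q^{2d+1}$, and $\cA(Z)$ is $\widehat G$-graded. For $\mu\in\bN^Z$ let $p_\mu=z^n$, where $n$ puts $\mu_a$ particles at the left endpoint of each arc $a$. We make $\cA(Z)$ and $\cV$ into $G$-graded objects, by using $p_{\mu'}^{-1}(\deg T)p_\mu$ for $T\in1_{\mu'}\cA(Z)1_\mu$ and $p_\mu^{-1}\deg f$ for $f\in1_\mu\cV$.

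\begin{defn}
Let $\cD(Z)$ be the derived category of perfect $G$-graded right dg-modules over $\cA(Z)$, with differentials of degree $t$.
\end{defn}

The group $G$ acts by shifts, $(\gamma M)_{\gamma\gamma'}=M_{\gamma'}$. Shifts by $q^it^j$ are called \emph{central}, and $\HOM$ denotes the sum of the $\Hom$-spaces over all central shifts. For $p\in\widehat G$ with $\mu=\mu(p)\in\bN^Z$ and $|\mu|=m$, put
\[
P_p=(p^{-1}p_\mu)\,1_\mu\cA(Z),\qquad P_n=P_{z^n}.
\]
Then $\gamma P_p=P_{p\gamma^{-1}}$. By Proposition~\ref{prop:basis},
\begin{equation}\label{eq:directed}
\HOM(P_n,P_n)=\Lambda_{\mu(n)},\qquad \HOM(P_n,P_{n'})=0\ \text{ unless }n\le n'.
\end{equation}

The algebra lies in $t$-degree zero. So every $M\in\cD(Z)$ is represented by a minimal bounded complex whose terms are central shifts of the $P_n$. The terms with a given $n$ form a complex $\mult_n(M)$ of free $\Lambda_{\mu(n)}$-modules. The functor $\mult_n$ is exact, and by minimality $\mult_n(M)$ is acyclic only if $P_n$ does not occur in $M$.

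Finally we put $\cV(M)=M\otimes^{\mathbf L}_{\cA(Z)}\cV$. In $\cV(P_p)=1_\mu\cV$ the element $f$ has degree $p^{-1}\deg f$. So the part of $\cV(P_n)$ lying over $h\in H$ is $\Lambda_{n+h}$ if $n+h\in\bN^I$, and is zero otherwise.

\section{The slide equivalences}\label{sec:slide}

\subsection{Joining}

In this subsection $Z^+$ is any arc diagram, and $\alpha<\beta$ are consecutive points on different arcs $a\ni\alpha$ and $b\ni\beta$. Let $Z'$ be the result of joining them, and put $E=X^0_{\alpha\to\beta}$. By Lemma~\ref{lem:koszul} the complex $(\cV^+,E)$ is the direct sum of an exact complex and of $\cV'$, which is the part with no particle at $\alpha$ or $\beta$.

\begin{prop}\label{prop:join}
The action on $\cV'$ identifies the homology of the dg-algebra $(\cA(Z^+),[E,-])$ with $\cA(Z')$.
\end{prop}

\begin{proof}
Choose the $\ell_i$ with $i\ne\beta$ algebraically independent, and put $\ell_\beta=\ell_\alpha+\epsilon$. Let $w_0$ be the value of $w$ at $\epsilon=0$. For small $\epsilon$ the filtration by $w$ refines the filtration by $w_0$. The differential changes one strand at a time, by one of the moves
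\[
(i,\alpha)\mapsto(i,\beta)\quad(i<\alpha),\qquad(\beta,j)\mapsto(\alpha,j)\quad(j>\beta),\qquad a\mapsto(\alpha,\beta),\qquad b\mapsto(\alpha,\beta).
\]
The first and third come from left multiplication by $E$, and the others from right multiplication. All of them preserve $w_0$. They raise $w$ by
\[
2\epsilon(\ell_\alpha-\ell_i)+\epsilon^2,\qquad 2\epsilon(\ell_j-\ell_\alpha)-\epsilon^2,\qquad\epsilon^2,\qquad\epsilon^2 .
\]
Call the two chords related by a move of the first or second kind a \emph{pair}. The value of $w_0(\br)$ determines how many strands of $\br$ belong to each pair.

A move $\rho\mapsto\rho'$ of the $r$-th strand multiplies the coefficient by $\prod_{s\neq r}(u_r+u_s)^{k_s}$. If $\rho_s$ covers $(i_s,j_s)$, the exponent $k_s$ is the change in the crossing number, minus $\un(j_s=\beta)$ for left multiplication or minus $\un(i_s=\beta)$ for right multiplication. From the definition of $\kappa$ we find
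\[
k_s=-\un(\rho_s=\rho')-
\begin{cases}
\un(i_s<i,\ j_s\in\{\alpha,\beta\})&\text{on the left, with }\rho'=(i,\beta),\\
\un(j_s>j,\ i_s\in\{\alpha,\beta\})&\text{on the right, with }\rho'=(\alpha,j).
\end{cases}
\]
The last term is nonzero only if $\rho_s$ belongs to a pair whose move raises $w$ by more than the move under consideration.

Now fix a graded piece for $w_0$. Suppose first that some pair occurs in it, and choose the one whose move raises $w$ most. Filter the piece by $w$, shifted in each homological degree so that this move preserves the filtration. By Proposition~\ref{prop:basis} the associated graded space is a summand of $\Lambda[B^+]$, and its differential is $X^0_{\rho\to\rho'}$. It is exact by Lemma~\ref{lem:koszul}.

If no pair occurs, the differential is $X^0_{a\to(\alpha,\beta)}+X^0_{b\to(\alpha,\beta)}$. By Lemma~\ref{lem:koszul} its homology consists of the coefficient functions that involve no chord $(\alpha,\beta)$ and do not distinguish $a$ from $b$. Together these form $\Lambda[B']$. They all lie in homological degree zero, so the spectral sequence of $w_0$ degenerates.

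A cycle $\sum c_{\br}\brak{\br}$ acts on $\cV'$ by its submatrix on the tuples that avoid $\alpha$ and $\beta$. Only those $\br$ with no chord having $\alpha$ or $\beta$ as an endpoint contribute. For these, the cycle condition says that $c_{\br}$ does not change when a strand $a$ is replaced by $b$. So the submatrix is $\sum_{\br\in(B')^m}c_{\br}\brak{\br}$, and it lies in $\cA(Z')$. We obtain a filtered map from the homology to $\cA(Z')$. On associated graded spaces it is the identity of $\Lambda[B']$.
\end{proof}

\subsection{Doubling}

Now let $Z^+$ be obtained from $Z$ by doubling $a$. Consider the projective module $P^+=\Lambda[Z^+]\otimes_{\Lambda[Z]}\cA(Z)$, and put
\[
\cE=\End_{\cA(Z)}(P^+),\qquad \cU=\cV(P^+)=\Lambda[Z^+]\otimes_{\Lambda[Z]}\cV\subset\cV^+.
\]
Over $\bK$ the algebra $\cE$ has a basis consisting of the matrices $\brak{\br}$ of $Z$, each with a choice of the arcs of $Z^+$ on which the particles start and end. Since $\Lambda[Z^+]$ is projective over $\Lambda[Z]$, the algebra $\cE$ consists of the equivariant combinations of these that preserve $\cU$.

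For $\bi\in(I^+)^m$ let $\nu(\bi)$ be the number of particles at $a_2^+$, and put
\[
\varpi(\bi)=\prod_{i_r=a_2^+,\ i_s=a_1^-}(u_r+u_s).
\]
Filter functions by the least value of $\nu$ on their support, and matrices by the least value of $\nu(\bj)-\nu(\bi)$ on their support. The part where this value is attained is the \emph{symbol}.

\begin{lem}\label{lem:mackey}
The module $\cU$ consists of the $f\in\cV^+$ whose value modulo $u_r+u_s$ does not change when $(i_r,i_s)=(a_2^+,a_1^-)$ is replaced by $(a_1^+,a_2^-)$. Moreover $\gr\cU=\varpi\cV^+$.
\end{lem}

\begin{proof}
Elements of $\Lambda[Z^+]$ and of $\cV$ satisfy these congruences. The symbol of any function that satisfies them is divisible by $\varpi$. It remains to check that $\cU$ and $\varpi\cV^+$ have the same Hilbert series. Fix the numbers $\mu_1,\mu_2$ of particles on $a_1,a_2$, and the number $k$ of particles over $a^+$. After cancelling a common factor, the required equality is the Vandermonde identity
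\[
\binom{\mu_1+\mu_2}{k}_{\!T}=\sum_\nu T^{\nu(\mu_1-k+\nu)}\binom{\mu_1}{k-\nu}_{\!T}\binom{\mu_2}{\nu}_{\!T}
\]
for Gaussian binomials in a variable $T$.
\end{proof}

\begin{prop}\label{prop:double}
We have $\gr\cE=\varpi\cA(Z^+)\varpi^{-1}$. If $i\notin\{a_2^+,a_1^-\}$, then $\varpi X_i^d\varpi^{-1}$ itself belongs to $\cE$.
\end{prop}

\begin{proof}
Consider the symbol of a basis matrix. A particle that rests on $a$ and passes from $a_2$ to $a_1$ is now forced to follow the chord $(a_2^+,a_1^+)$. One that passes from $a_1$ to $a_2$ must follow $(a_1^-,a_2^-)$. So the symbols have the same supports as the matrices $\brak{\br}$ of $Z^+$.

We claim that each symbol is proportional to $\varpi\brak{\br}\varpi^{-1}$. Suppose that the $r$-th particle rests at $k\in I^+$ and that the $s$-th goes from $i$ to $j$. By~\eqref{eq:rest}, the exponent of $u_r+u_s$ in the ratio of the two entries is $f_k(j)-f_k(i)$, where
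\[
f_k(i)=\un(i\ge k)-\un(\bar\imath\ge\bar k)-\un(\{i,k\}=\{a_2^+,a_1^-\}).
\]
This equals $-\un(i=a_2^+)$ for both endpoints $k$ of $a_1$. It equals $-\un(i=a_1^-)$ for both endpoints of $a_2$, and it is zero for all other $k$. So it depends only on the arc containing $k$, which proves the claim. Symbols of elements of $\cE$ preserve $\gr\cU=\varpi\cV^+$. Hence $\gr\cE\subset\varpi\cA(Z^+)\varpi^{-1}$.

For the converse we lift the generators. The ring $\Lambda[Z^+]$ lies in $\cE$. The operators $X^d_{a_2\to a_1}$ and $X^d_{a_1\to a_2}$ on $\Lambda[Z^+]$ are $\Lambda[Z]$-linear, so they lie in $\cE$ as well. Their symbols are $\varpi X_i^d\varpi^{-1}$ for $i=a_2^+$ and $i=a_1^-$.

For any other $i$, the operator $\varpi X_i^d\varpi^{-1}$ moves a particle $r$ from $i$ to $i+1$ with the same coefficient as the generator $X_{\bar\imath}^d$ of $\cA(Z)$, up to an extra factor $\prod_s(u_r+u_s)$. This product runs over the particles on $a_1$ if $i+1=a_2^+$, over those on $a_2$ if $i+1=a_1^-$, and is empty otherwise. So the operator lies in $\cE\otimes\bK$ and preserves $\cV^+$. It also preserves the congruences of Lemma~\ref{lem:mackey}. Indeed, a term that moves neither of the two particles in a congruence preserves it, and a term that moves one of them vanishes modulo their sum because of the extra factor.
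\end{proof}

\subsection{The equivalence}\label{ssec:equiv}

Let $Z'$ be obtained by sliding $b$ over $a$, with $Z^+$, $\alpha$ and $\beta$ as in \S\ref{ssec:arcdiag}. Put $\eta=e_\beta-e_\alpha$. By Proposition~\ref{prop:double} the operator $\widehat E=\varpi E\varpi^{-1}$ is a differential on $P^+$.

\begin{lem}\label{lem:formal}
We have $H(\cU,\widehat E)\cong\cV'$, and the action on this module identifies $H(\cE,[\widehat E,-])$ with $\cA(Z')$.
\end{lem}

\begin{proof}
The operator $\widehat E$ preserves $\nu$. For the associated graded complexes the statement follows from Lemma~\ref{lem:mackey} and Propositions~\ref{prop:double} and~\ref{prop:join}. Both complexes are also graded by the quotient of $\bZ^{I^+}$ by $\eta$ and $e_{a_2^+}-e_{a_1^+}+e_{a_1^-}-e_{a_2^-}$. The lattice $\bZ^{I'}$ maps isomorphically onto this quotient. So each homogeneous part of $\cV'$ or of $\cA(Z')$ lies in a single filtration degree. The spectral sequences therefore degenerate, and each homology is canonically identified with its associated graded space, compatibly with products.
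\end{proof}

We now keep track of the gradings. For $n\in\bZ^{I^+}$ write $\mu_1,\mu_2$ for the components of $\mu(n)$ on $a_1,a_2$, and put
\[
Q(n)=n_{a_2^+}n_{a_1^-}-n_{a_1^+}n_{a_2^-}=n_{a_2^+}\,\mu_1-n_{a_1^+}\,\mu_2 .
\]
For $h\in H^+$ we have
\begin{equation}\label{eq:Q}
Q(n+h)-Q(n)=h_{a_2^+}\,\mu_1-h_{a_1^+}\,\mu_2=\omega(h,n)-\omega(\bar h,\bar n).
\end{equation}
Define $\pi\colon\widehat G^+\to\widehat G$ by $\pi(z^nq^it^j)=z^{\bar n}q^{i+Q(n)}t^j$. By~\eqref{eq:Q} we have $\pi(p\gamma)=\pi(p)\pi(\gamma)$ for $\gamma\in G^+$. For $p\in\widehat G^+$ with $\mu=\mu(p)$, put
\[
P_p^+=q^{-\mu_1\mu_2}\,\Lambda_\mu\otimes_{\Lambda_{\bar\mu}}P_{\pi(p)},
\]
and put $P^+_p=0$ if $\mu$ has a negative entry. This is a sum of shifts of $P_{\pi(p)}$, with the balanced quantum binomial $\qbin{\mu_1+\mu_2}{\mu_1}$ as graded multiplicity. A function $\varpi f$ has degree $\pi(p^{-1}\deg f)$ in $\cV(P_p^+)$, because
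\[
2n_{a_2^+}n_{a_1^-}+n_{a_2^+}n_{a_1^+}+n_{a_1^-}n_{a_2^-}-\mu_1\mu_2=Q(n).
\]

The element $\delta=t^{-1}qz^\eta$ commutes with the subgroup $\widehat G'\subset\widehat G^+$, and $\widehat E\colon P_p^+\to P^+_{\delta p}$ has degree $t$. For $p\in\widehat G'$ we thus obtain an object of $\cD(Z)$,
\begin{equation}\label{eq:complex}
C_p=\Bigl(\bigoplus_{j\in\bZ}P^+_{\delta^jp}\,,\ \widehat E\Bigr).
\end{equation}
Define an isomorphism $\iota\colon G'\to G$ by $\iota(\gamma)=\pi(\delta^j\gamma)$, where $j$ is the integer for which $\delta^j\gamma\in G^+$. For cut systems we have $H'=H_1(\Sigma)=H$. In these terms $\iota$ fixes $q$ and $t$, and has the form
\begin{equation}\label{eq:shear}
\iota(z^h)=z^h\,(t^{-1}q)^{r(h)}\qquad\text{for some linear }r\colon H\to\bZ.
\end{equation}

\begin{thm}\label{thm:slide}
There is a dg $(\cA(Z'),\cA(Z))$-bimodule $\cB$, on which $\Lambda$ acts centrally and $\cA(Z')$ acts with degrees transported by $\iota$, such that:
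\begin{enumerate}
\item the functor $\Phi=-\otimes^{\mathbf L}\cB\colon\cD(Z')\to\cD(Z)$ is an equivalence, and $\Phi(P_p)\cong C_p$;
\item we have $\cV(\Phi M)_{\iota(\gamma)}\cong\cV'(M)_\gamma$ on homology, $\Lambda$-linearly.
\end{enumerate}
\end{thm}

\begin{proof}
The dg-algebra $\cE$ is the endomorphism algebra of $P^+=\bigoplus_\mu C_{p_\mu}$. Grade it by $G'$ through $\iota$. By the computation of degrees above, the isomorphisms of Lemma~\ref{lem:formal} are $G'$-graded. In particular the homology of $\cE$ lies in $t$-degree zero. Truncation gives quasi-isomorphisms $\cE\leftarrow\tau_{\le0}\cE\to\cA(Z')$, and we put
\[
\cB=\cA(Z')\otimes^{\mathbf L}_{\tau_{\le0}\cE}P^+ .
\]
Then $\Phi$ is fully faithful and sends $P_p$ to $C_p$. The module $\cB\otimes^{\mathbf L}\cV$ has homology $\cV'$, which lies in a single $t$-degree. So it is quasi-isomorphic to $\cV'$, which gives (2).

Identify $I'$ with $I$ by following the endpoints through the slide. Let $\lambda$ be the automorphism of $\bZ^I$ that fixes every $e_i$ except that of the moving endpoint. To this one it adds $e_j-e_i$, where the slide runs along $a$ from $i$ to $j$. The term of $C_{z^n}$ with $\mu_1=0$ is a central shift of $P_{\lambda(n)}$, and all other terms have fewer particles on $b$. By induction on that number, the image of $\Phi$ contains every $P_n$.
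\end{proof}

In the Grothendieck group $t$ acts by $-1$, and~\eqref{eq:complex} gives
\begin{equation}\label{eq:K0slide}
[\Phi P_{n'}]=\sum_{n=n'+j\eta}(-q)^{-j}\,q^{-Q(n)}\qbin{\mu_1+\mu_2}{\mu_1}[P_{\bar n}],
\end{equation}
where the sum is over those $j$ for which $\mu(n)$ is nonnegative.

\section{The categorical action of the mapping class group}\label{sec:action}

Let $Z$ be a cut system. By a \emph{loop functor} we mean a composite $\Phi\colon\cD(Z)\to\cD(Z)$ of slide equivalences and their inverses along a closed path of cut systems. It is given by a bimodule, and it satisfies Theorem~\ref{thm:slide}(2) for an automorphism $\iota$ of the form~\eqref{eq:shear}. We call $\Phi$ \emph{trivial} if $\iota$ is the identity and the bimodule is quasi-isomorphic to $\cA(Z)$. Since $\iota$ does not depend on $m$, and $\cA_0(Z)=\Bbbk$, we may assume $m\ge1$.

\begin{lem}\label{lem:rigid}
A loop functor that sends each $P_n$ to a central shift of itself is trivial.
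\end{lem}

\begin{proof}
Take $n\in\bN^I$ and compare $\cV(\Phi P_n)$ with $\cV(P_n)$. The parts over $0\in H$ show that the shift is trivial. Both modules then lie in $t$-degree zero, so $r$ vanishes on every $h$ with $n+h\in\bN^I$. These $h$ span $H$ as $n$ varies. Hence $\iota$ is the identity. The bimodule now has homology in $t$-degree zero only. It is therefore $\cA(Z)$, with the left action twisted by a graded $\Lambda$-algebra automorphism $f$ that fixes each $1_\mu$.

Extend scalars to $\bK$. The algebra $\cA(Z)\otimes\bK$ is the sum of $\Lambda[Z]\otimes\bK=\bK^{Z^m}$ and a nilpotent ideal. So its ungraded Grothendieck group modulo $2$ is $H_1(\Sigma;\Bbbk)^{\otimes m}$, with the tuples of arcs as a basis. By the definition of $P^+$, a slide acts on it by the $m$-th tensor power of $c\mapsto a+b$, which is the identity of $H_1(\Sigma;\Bbbk)$. Thus $f$ fixes each primitive idempotent of $\bK^{Z^m}$, and $f$ is the identity on $\Lambda[Z]$.

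By Proposition~\ref{prop:basis}, $X_i^01_\mu$ spans the elements of its degree in $\cA(Z)1_\mu$, so $f$ fixes it. The operator $X_i^{d+1}$ is the commutator of $X_i^d$ with the sum of the variables on the arc through $i$. So $f$ fixes all the generators.
\end{proof}

\begin{lem}\label{lem:tree}
The functor of a tree loop is trivial.
\end{lem}

\begin{proof}
Let $N\subset\bZ^I$ be spanned by the differences of points in the same block. The quotient $\bZ^I/N$ is the same for all cut systems in the loop. By~\eqref{eq:complex} and the last paragraph of the proof of Theorem~\ref{thm:slide}, a slide inside a block identifies the subcategories generated by the $P_n$ with $n$ in a given coset of $N$.

Fix one block. If a neighboring block has more than one point, we can slide one of its points into the fixed block. So after conjugating the functor, we may assume that the tree is a star centered at the fixed block. Then $N$ is supported on that block.

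Given $P_n$, choose $n^*\in\bN^I$ with $\mu(n^*)=\mu(n)$, so that on each arc all particles sit at one endpoint and none is in the central block. Put $h=n^*-n$. If $n'\in n+N$ and $n'\ne n$, then $n'+h$ has a negative entry. So for any $M$ whose terms lie in the coset $n+N$, the part of $\cV(M)$ over $h$ is $\mult_n(M)$, up to a shift.

Apply this to $M=\Phi(P_{n_0})$ and $n\in n_0+N$. By Theorem~\ref{thm:slide}(2), $\mult_n(M)$ is acyclic for $n\ne n_0$. For $n=n_0$ its homology lies in one $t$-degree, and is a shift of $\Lambda_{\mu(n_0)}$ as a $\Lambda$-module. It is then maximal Cohen--Macaulay over the polynomial ring $\Lambda_{\mu(n_0)}$, hence free of rank one. So $M$ is a central shift of $P_{n_0}$, and Lemma~\ref{lem:rigid} applies.
\end{proof}

\begin{lem}\label{lem:comm}
The functor of a commutation loop is trivial.
\end{lem}

\begin{proof}
Define the \emph{height} of $n$ as the number of particles that $\mu(n)$ puts on $\{b,b'\}$. Let $\cD_{<k}$ be generated by the $P_n$ of height less than $k$. By the proof of Theorem~\ref{thm:slide}, each of the four slides identifies these subcategories. Modulo $\cD_{<k}$ it sends each $P_n$ of height $k$ to a central shift of $P_{\lambda(n)}$. The maps $\lambda$ of the two slides commute, because the moving endpoints do not lie on $a$ or $a'$. So the minimal complex of $M=\Phi(P_n)$ has one term $P_n$, and all its other terms have smaller height.

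By induction on the height, $\Phi$ fixes each of these other terms $P_{n'}$ up to a central shift. Hence, by~\eqref{eq:directed},
\[
\HOM(P_{n'},M)\ne0\ \Rightarrow\ n'\le n,\qquad \HOM(M,P_{n'})\ne0\ \Rightarrow\ n\le n' .
\]
Refine $\le$ to a total order on the indices that occur in $M$. If $n'$ is the largest, then $\HOM(P_{n'},M)$ is the homology of $\mult_{n'}(M)$, which is nonzero. This forces $n'=n$. If $n'$ is the smallest, then $\HOM(M,P_{n'})$ is the homology of the dual of $\mult_{n'}(M)$, and again $n'=n$. So there are no other terms, and Lemma~\ref{lem:rigid} applies.
\end{proof}

By Theorem~\ref{thm:bene} and the last two lemmas, any two cut systems determine an equivalence $\Phi_{Z,Z'}\colon\cD(Z')\to\cD(Z)$, whose bimodule is well defined up to quasi-isomorphism. A mapping class $\phi$ identifies the arc diagrams of $Z$ and $\phi(Z)$. Composing this identification with $\Phi_{Z,\phi(Z)}$ gives an autoequivalence $\Phi_\phi$ of $\cD(Z)$. We write $\cB_\phi$ for its bimodule and $\iota_\phi$ for the associated automorphism of $G$, which lifts $\phi_*$. Since $\Phi_{Z,\phi(Z)}\Phi_{\phi(Z),\phi\psi(Z)}\cong\Phi_{Z,\phi\psi(Z)}$, we have proved the main result of this section.

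\begin{thm}\label{thm:action}
The slide equivalences define an action of $\Mod(\Sigma)$ on $\cD_m(Z)$, up to isomorphism, by invertible dg-bimodules $\cB_\phi$.
\end{thm}

\section{The homology of a fibered knot}\label{sec:knots}

\subsection{Finite global dimension}

\begin{prop}\label{prop:smooth}
If $Z$ is a cut system, then $\cA(Z)$ has a finite resolution by finitely generated graded projective bimodules.
\end{prop}

\begin{proof}
The simple graded modules are the one-dimensional tops $S_n$ of the $P_n$ and their central shifts. The generators of the minimal bimodule resolution are counted by the Ext-groups between them. So we have to show that these groups, summed over all shifts, are finite dimensional.

For dg-modules $M,M'$ with finite dimensional homology, call the set of $h\in H$ with $\HOM(M,z^hM')\ne0$ their \emph{support}. The minimal resolution of $S_n$ involves only the $P_{n'}$ with $n'\le n$. Since $M$ and $M'$ are finite extensions of simple modules, their support is bounded below for $\le$.

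Choose $\phi\in\Mod(\Sigma)$ acting by $-1$ on $H$. The equivalence $\mathbf R\!\Hom(\cB_\phi,-)$ preserves finite dimensional homology, because $\cB_\phi$ is perfect on the right. It changes supports into their negatives. So supports are also bounded above, and hence are finite.

Finally, $\HOM(S_n,S_{n'})$ can be computed over the endomorphism algebra of the finitely many $P_{n''}$ with $n'\le n''\le n$. By~\eqref{eq:directed} this is a noetherian triangular algebra with polynomial rings on the diagonal. It has finite global dimension, so $\HOM(S_n,S_{n'})$ is finite dimensional.
\end{proof}

\subsection{Definition and invariance}

Let $K\subset S^3$ be an oriented fibered knot with fiber $\Sigma$ and monodromy $\phi$. Thus $S^3$ is obtained from $\Sigma\times[0,1]$ by gluing $(p,1)$ to $(\phi(p),0)$ and collapsing $\{p\}\times[0,1]$ for each $p\in\partial\Sigma$. The conjugacy class of $\phi$ is an invariant of $K$. We assume $g\ge1$, and for the unknot we put $\cH(K)=\Bbbk$.

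\begin{defn}
Let $\cH_m(K)$ be the Hochschild homology $\HH(\cA_m(Z),\cB_\phi)$ over $\Bbbk$.
\end{defn}

The product of the degrees of the factors of a Hochschild chain is preserved by the face maps only up to the relation $\gamma\sim\iota_\phi(\gamma')\,\gamma\,\gamma'^{-1}$. So $\cH_m(K)$ is graded by the classes of this relation. The determinant of $1-\phi_*$ is the value at $1$ of the Alexander polynomial, which is $\pm1$. Hence each class contains exactly one central element $q^it^j$. This defines $\cH_m^{i,j}(K)$.

Let $\tr\colon\bZ[G]/(t+1)\to\bZ[q^{\pm1}]$ send each $\gamma$ to the central element of its class. Write $[1_\mu\cB_\phi]=\sum_{\mu'}b_{\mu\mu'}[1_{\mu'}\cA(Z)]$, with $b_{\mu\mu'}\in\bZ[G]/(t+1)$, for the action of $\phi$ on the Grothendieck group.

\begin{thm}\label{thm:inv}
The triply graded space $\cH(K)$ is an invariant of the oriented knot $K$. Each $\cH_m(K)$ is finitely generated over $\Lambda$, and
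\begin{equation}\label{eq:lefschetz}
\chi_K(x,q)=\sum_{\mu\in\bN^Z}x^{|\mu|}\tr(b_{\mu\mu})\ \in\ 1+x\,\bZ[q^{\pm1}]\llbracket x\rrbracket .
\end{equation}
\end{thm}

\begin{proof}
By \S\ref{sec:action}, changing $Z$ or conjugating $\phi$ conjugates $\cB_\phi$ by an invertible bimodule. This does not change Hochschild homology. The degrees are transported by an isomorphism that fixes $q$ and $t$, so the bigrading is preserved.

Compute $\cH_m(K)$ with the resolution of Proposition~\ref{prop:smooth}. We get a finite extension of shifts of the complexes $1_\mu\cB_\phi1_{\mu'}$, so the homology is finitely generated over $\Lambda$. Let $C$ be the matrix of graded dimensions of the spaces $1_\mu\cA(Z)1_{\mu'}$. The matrix of graded Euler characteristics of the $1_\mu\cB_\phi1_{\mu'}$ is $bC$. The generators of the resolution, counted with signs, form the matrix $C^{-1}$, as one sees by tensoring it with simple modules. So the Euler characteristic is obtained by applying $\tr$ to the trace of $bC\,C^{-1}=b$.
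\end{proof}

\section{Categorification of the Gukov--Manolescu series}\label{sec:euler}

We identify the Grothendieck groups with a module over the skein algebra of $\Sigma$. The trace of $\phi$ on this module and the Kauffman bracket in $S^3$ then give two twisted traces on the skein algebra, and we show that they are proportional. We work over $\bC\hh$, with
\[
A=e^{\hbar/4},\qquad q=A^2,\qquad \theta=\sqrt{-1}\,A^{-1},\qquad\text{so that }\theta^2=-q^{-1}.
\]

\subsection{The stated skein algebra}

The stated skein algebra of $\Sigma\setminus\{*\}$ is spanned by framed tangles in $\Sigma\times(0,1)$ whose endpoints lie over the edge, at distinct heights, and carry states $\pm$. The product $D_1D_2$ stacks $D_1$ above $D_2$. The algebra is graded by half the sum of the states. We write $\cL=\bigoplus_d\cL_d$ for its degreewise $\hbar$-adic completion, on which $\Mod(\Sigma)$ acts. We use the following facts from~\cite{Le,CL}.

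\smallskip

(a) The Kauffman relations hold. A trivial arc whose right end is the higher one has the value $A^{-1/2}$ if its states from top to bottom are $(+,-)$. It has the value $-A^{-5/2}$ if they are $(-,+)$, and $0$ otherwise. These rules identify the stated skein module of a ball with one marked interval with the ground ring.

\smallskip

(b) Take two endpoints at positions $i<j$ that are consecutive in height, and list their states with the higher endpoint first. Let $D_\cup$ be the tangle in which they are joined. The exchange relations read
\begin{gather}
(\varepsilon_i,\varepsilon'_j)=A^{-\varepsilon\varepsilon'}(\varepsilon'_j,\varepsilon_i)\qquad\text{unless }\varepsilon=+,\ \varepsilon'=-,\label{eq:good}\\
(+_i,-_j)=A^{-1}(+_j,-_i)+A^{1/2}D_\cup,\qquad(-_j,+_i)=A^2(+_j,-_i)+A^{-1/2}D_\cup.\label{eq:bad}
\end{gather}

(c) Each $\cL_d$ is topologically free, and $\cL/\hbar\cL$ is naturally the coordinate ring of the variety of twisted flat $SL_2$-bundles trivialized along the edge. A spin structure identifies this variety with $\Hom(\pi_1\Sigma,SL_2(\bC))$. Up to signs, the four stated versions of an arc become the entries of its holonomy, and those of degree zero become the diagonal entries.

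\smallskip

Since $1-\phi_*$ is invertible modulo $2$, there is a $\phi$-invariant spin structure. We use it in (c), which makes the identification $\phi$-equivariant.

\subsection{A Verma module over the skein algebra}

Let $\cI$ be the closed left ideal of $\cL$ generated by the elements of negative degree, and put
\[
M=\cL/\cI=\bigoplus_{m\ge0}M_m.
\]
Then $M_0$ is an algebra that acts on $M$ on the right, and $\Mod(\Sigma)$ acts compatibly on $\cL$, $M$ and $M_0$. For an arc $a$ with endpoints $i<j$ define
\[
\xi_a=A^{-1/2}(+_j,+_i),\qquad Y_a=A^{1/2}(+_j,-_i),\qquad y_a=\theta Y_a .
\]

\begin{lem}\label{lem:flat}
Each $M_m$ is topologically free. For every cut system $Z$ we have $M/\hbar M=\bC[\xi_a,y_a^{\pm1}:a\in Z]$.
\end{lem}

\begin{proof}
Let $Y'_a$ and $\zeta_a$ be the other two stated versions of $a$, of degrees $0$ and $-1$. Consider the ordered products of a monomial in the $\xi_a$, then a power of either $Y_a$ or $Y_a'$ for each $a$, then a monomial in the $\zeta_a$. By (c) they form a topological basis of $\cL$. Let $\cI'\subset\cI$ be the closed span of those that contain some $\zeta_a$. It contains all elements of negative degree, so $\cI$ is the closure of $\sum_a\cL\zeta_a$. Reordering a product of $\zeta$'s changes it by $\hbar$ times an element of negative degree. Hence $\cL\zeta_a\subset\cI'+\hbar\cI$, and by iteration $\cI=\cI'$.
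\end{proof}

In particular the $y_a$ are invertible in $M_0$. Consider any family of disjoint arcs, with set of endpoints $I$. Attach to $\xi_a$ the vector $e_j+e_i$, and to $y_a^{\pm1}$ and $Y_a^{\pm1}$ the vector $\pm(e_j-e_i)$. Any two $\xi$'s, and any two $y$'s, satisfy
\begin{equation}\label{eq:qcomm}
DD'=A^{-\omega(\sigma,\sigma')}D'D,
\end{equation}
where $\sigma,\sigma'$ are their vectors. For the $\xi$'s this holds in $\cL$ by~\eqref{eq:good}. The same is true for $Y_a$ and $Y_b$, unless one arc, say $a$, lies entirely to the left of the other. In that case use~\eqref{eq:good} to bring the rightmost endpoint to the top and the leftmost to the bottom, and apply~\eqref{eq:bad} to the other two. The terms that end in $\zeta_a$ lie in $\cI$. Both products then equal the same multiple of $D_\cup$ in $M_0$, as required.

The \emph{normalized product} of elements $D_1,\dots,D_k$ with vectors $\sigma_1,\dots,\sigma_k$ is
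\[
\{D_1\cdots D_k\}=A^{\frac12\sum_{r<s}\omega(\sigma_r,\sigma_s)}D_1\cdots D_k .
\]
Let $\sigma\in\bZ^I$ be such that $\mu(\sigma)$ has even nonnegative entries. We write $v_\sigma\in M$ for the normalized product of $\xi$'s followed by $y^{\pm1}$'s whose vectors add up to $\sigma$. It is well defined by~\eqref{eq:qcomm}.

\begin{lem}\label{lem:triangle}
Let disjoint arcs $a,b,c$ bound a triangle whose corners are three segments of the edge. Let the leftmost corner run from $\alpha\in a$ to $\beta\in b$, and put $\eta=e_\beta-e_\alpha$. Identify the endpoints of $c$ with the neighboring endpoints of $a$ and $b$, and let $\sigma_c$ and $h_c$ be the vectors of $\xi_c$ and $y_c$. Then in $M$
\[
\xi_c=\theta\,v_{\sigma_c+\eta}+\theta^{-1}v_{\sigma_c-\eta},\qquad y_c=\theta^j\,v_{h_c+j\eta},
\]
where the $v$'s are formed from $a$ and $b$, and $j=\pm1$ is such that $\mu(h_c+j\eta)=0$.
\end{lem}

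\begin{proof}
Apply the first relation in~\eqref{eq:bad} at the leftmost corner. The other two endpoints have state $+$ and lie further right, so~\eqref{eq:good} lets us change their heights freely. We get $\xi_c=\{\xi_aY_b\}-A^{-2}\{\xi_bY_a\}$, which is the first formula.

For the second formula apply~\eqref{eq:bad} at the middle corner, with the side that comes from the leftmost corner placed below the other. One term then lies in $\cI$. The endpoints of $c$ lie just to the left of the far end of $a$, and just to the right of the far end of $b$. If the middle corner is between $b$ and $c$, the second relation in~\eqref{eq:bad} gives $Y_a=\{Y_bY_c\}$. Thus $y_c=\theta\{y_ay_b^{-1}\}$, and here $j=1$. If it is between $c$ and $a$, the first relation gives $Y_b=-A^{-2}\{Y_aY_c\}$. Thus $y_c=\theta^{-1}\{y_by_a^{-1}\}$, and here $j=-1$.
\end{proof}

\subsection{Grothendieck groups}

\begin{prop}\label{prop:K0}
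The maps
\[
K_0(\cD_m(Z))\to M_m,\qquad [P_n]\mapsto v_{2n}\Big/\prod_{a\in Z}[\mu(n)_a]!\,,
\]
commute with the slide functors. They send the shift $z^{-h}$ to right multiplication by $v_{2h}$, and the classes $[1_\mu\cA(Z)]$ to a basis of $M_m$ over $M_0$.
\end{prop}

\begin{proof}
We have $z^{-h}P_n=q^{-\omega(n,h)}P_{n+h}$ and $v_{2n}v_{2h}=q^{-\omega(n,h)}v_{2n+2h}$. Together with Lemma~\ref{lem:flat} this proves the second sentence.

A slide relates two of the three cut systems obtained by omitting one side of a triangle. One of the three is joined to the other two by slides at the leftmost corner. By \S\ref{sec:action} it suffices to treat such slides. Write $v$, $v^+$ and $v'$ for the elements attached to $Z$, $Z^+$ and $Z'$. Let $k_\alpha$ and $k_\beta$ be the exponents in $v_\sigma^+$ of the $\xi$'s of the arcs through $\alpha$ and $\beta$. We claim that
\begin{equation}\label{eq:skeinslide}
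v'_{\sigma'}=\sum_{\sigma=\sigma'+j\eta}\theta^j\qbin{k_\alpha+k_\beta}{k_\alpha}v^+_\sigma,
\end{equation}
where the sum is over those $j$ for which $v_\sigma^+$ is defined.

If $v'_{\sigma'}$ contains no $\xi_c$, this follows from the second formula of Lemma~\ref{lem:triangle}. We continue by induction, multiplying on the left by $\xi_c$. The left side becomes $A^{-\omega(\sigma_c,\sigma')/2}v'_{\sigma'+\sigma_c}$. On the right side we move $\xi_c$ past the $\xi$'s of $v_\sigma^+$, whose total vector we call $\sigma_\xi$. By~\eqref{eq:qcomm} and the true position of the endpoints of $c$, this gives the factor $A^{-\omega(\sigma_c,\sigma_\xi)-k_\alpha+k_\beta}$. We then apply Lemma~\ref{lem:triangle}. Since $\omega(\eta,\sigma_\xi)=-k_\alpha-k_\beta$ and $\omega(\eta,\sigma)=0$, we obtain
\[
\xi_c\,v_\sigma^+=A^{-\omega(\sigma_c,\sigma')/2}\bigl(\theta\,q^{-k_\alpha}\,v^+_{\sigma+\sigma_c+\eta}+\theta^{-1}q^{k_\beta}\,v^+_{\sigma+\sigma_c-\eta}\bigr).
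\]
So~\eqref{eq:skeinslide} follows from Pascal's rule for balanced quantum binomials.

The arcs $a_1$ and $a_2$ are isotopic. Hence $v^+_{2n}$ and $v_{2\bar n}$ differ only in the normalizing factor between the $\xi$'s and the $y$'s. By~\eqref{eq:Q} this gives $v^+_{2n}=q^{-Q(n)}v_{2\bar n}$. Now put $\sigma'=2n'$ in~\eqref{eq:skeinslide}, so that $j$ is even, and divide by the quantum factorials. The result is~\eqref{eq:K0slide}.
\end{proof}

By~\eqref{eq:skeinslide}, the monodromy acts on $M_0$ by $\phi(v_k)=\theta^{r(k)}v_{\phi_*k}$ for $k\in H$, with $r$ linear. There is a unique functional $\tr\colon M_0\to\bC\hh$ with $\tr(1)=1$ and $\tr(ff')=\tr(f'\phi(f))$. It is given by
\begin{equation}\label{eq:tr}
\tr(v_h)=\theta^{-r(k)}A^{-\omega(k,\phi_*k)/2},\qquad k=(\phi_*-1)^{-1}h,
\end{equation}
and it extends the functional of \S\ref{sec:knots}. Let $T$ be an endomorphism of $M$ with $T(vf)=T(v)\phi(f)$ for $f\in M_0$. We define $\Tr_m(T)$ by applying $\tr$ to the sum of the diagonal entries of $T$ in a basis of $M_m$ over $M_0$. This does not depend on the basis. For $D\in\cL$ put
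\[
\tau_x(D)=\sum_{m\ge0}x^m\Tr_m(D\circ\phi).
\]
Formula~\eqref{eq:lefschetz}, Proposition~\ref{prop:K0} and cyclicity of the trace give
\begin{equation}\label{eq:tau}
\tau_x(1)=\chi_K(x,q),\qquad \tau_x(D_1D_2)=x^d\,\tau_x(D_2\,\phi(D_1))\quad\text{for }D_1\in\cL_d .
\end{equation}

\subsection{Twisted traces}

\begin{lem}\label{lem:rational}
Each coefficient of the $\hbar$-expansion of $\tau_x(D)$ is a rational function of $x$ whose denominator is a power of $\det(1-x\phi_*)$. Moreover $\tau_x(1)\equiv\det(1-x\phi_*)^{-1}$ modulo $\hbar$.
\end{lem}

\begin{proof}
Let $\cO=\bC[\xi_a,y_a^{\pm1}]$. Identify $M$ degreewise with $\cO\hh$, by means of the products of a normalized monomial in the $\xi_a$ with a normalized monomial in the $y_a$. For $\psi\in\{\mathrm{id},\phi\}$ let $\psi_0$ be the induced automorphism of $\cO$. Call an operator $\sum_j\hbar^jT_j$ \emph{$\psi$-differential} if each $T_j\psi_0^{-1}$ is a differential operator on $\cO$. We claim that $T=D\circ\psi$ is $\psi$-differential for all $D\in\cL$.

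For a coordinate $f$, let $\hat f$ be left multiplication by $\xi_a$ or right multiplication by $y_a^{\pm1}$. The operators $\hat f$ and $\psi\hat f\psi^{-1}$ are $\mathrm{id}$-differential, with leading terms $f$ and $\psi_0(f)$. For $\psi=\mathrm{id}$ this follows from~\eqref{eq:qcomm}. For $\psi=\phi$ we also use the claim for $\mathrm{id}$, which is proved first. Since $\cL$ is commutative modulo $\hbar$, we have
\[
T\hat f-(\psi\hat f\psi^{-1})\,T=\hbar\,D'\circ\psi
\]
for some $D'\in\cL$. We now argue by induction on $j$, for all $D$ at once. The coefficient of $\hbar^j$ in this identity shows that the commutator of $T_j\psi_0^{-1}$ with each generator $\psi_0(f)$ of $\cO$ is a differential operator. So $T_j\psi_0^{-1}$ is one too, and the claim follows.

The automorphism $\phi_0$ acts linearly on the $\xi_a$, by a matrix $L(y)$. MacMahon's master theorem gives
\[
\sum_mx^m\operatorname{trace}\bigl(\operatorname{Sym}^m(UL(y))\bigr)=\det(1-xUL(y))^{-1}\qquad\text{for }U\in GL_{2g}.
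\]
The differential operators in $\xi$ that preserve the degree are generated by $\mathfrak{gl}_{2g}$. So inserting a differential operator into the trace amounts to differentiating this identity in $U$ and $y$, multiplying by functions of $y$, and putting $U=1$.

By~\eqref{eq:tr}, each coefficient of $\tr(v_h)$ is a polynomial in $h$ times a fixed character of $H$. So each coefficient of $\tr$ is a finite combination of derivatives at one point of the torus with coordinates $y_a$. This point is fixed by $\phi$, hence corresponds under (c) to the trivial representation. There $L(y)$ is the matrix of $\phi_*$ on $H\otimes\bC$. Both statements follow.
\end{proof}

Since $\det(1-\phi_*)=\pm1$, we can substitute any power of $q$ for $x$ in these rational functions and obtain an element of $\bC\hh$. All substitutions below are meant in this sense.

Now remove from $S^3$ a small neighborhood of a closed interval of the edge that contains the positions of all endpoints. What remains is a ball, and tangles in $\Sigma\times(0,1)$ become tangles in this ball. By (a) we obtain a functional $\ev\colon\cL\to\bC\hh$ with $\ev(1)=1$.

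\begin{lem}\label{lem:unique}
We have $\tau_{q^2}=\tau_{q^2}(1)\cdot\ev$.
\end{lem}

\begin{proof}
The endpoints of a tangle in the ball can be placed on a meridian of $K$, in the order of their heights. To compute $\ev$, we expand the tangle into crossingless matchings in a disc bounded by this circle, and evaluate each arc by (a). Suppose the highest endpoint has state $\varepsilon$, and move it along the circle until it becomes the lowest. By (a) the value of every matching is divided by $-A^{2\varepsilon}$. Pushing $D_1\in\cL_d$ through the top page therefore gives
\[
\ev(D_1D_2)=q^{2d}\ev(D_2\,\phi(D_1)).
\]
By~\eqref{eq:tau} the functional $\tau_{q^2}-\tau_{q^2}(1)\ev$ satisfies the same identity, and it vanishes on $1$.

Suppose this functional is not zero. Divide it by the largest possible power of $\hbar$ and reduce modulo $\hbar$. We get a nonzero functional on $\cL/\hbar\cL$ that kills $1$ and the ideal generated by all $D-\phi(D)$. By (c), the quotient by this ideal is the coordinate ring of the scheme of $SL_2$-representations of
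\[
\pi_1\Sigma\big/\langle\!\langle\gamma^{-1}\phi(\gamma)\rangle\!\rangle=\pi_1S^3=1 .
\]
This ring is $\bC$, which is a contradiction.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{thm:euler}
For every fibered knot $K\subset S^3$ we have $R_K(x)=c_K\,x^g\chi_K(x,q)$, where $c_K\in\bQ\hh$ is the inverse of $q^{2g}\chi_K(q^2,q)$.
\end{thm}

\begin{proof}
Let $\partial$ be the arc that cuts off a small neighborhood of $*$. Its endpoints are the leftmost and the rightmost of all, so~\eqref{eq:good} gives $Y_\partial D=q^{2d}DY_\partial$ for $D\in\cL_d$. The homology class of $\partial$ is zero. Complete $Z\cup\{\partial\}$ to a triangulation and apply Lemma~\ref{lem:triangle} to its triangles. This shows that the image of $Y_\partial$ in $M_0$ is a power $\theta^l$. Hence $Y_\partial$ acts on $M_m$ by the scalar $\theta^lq^{2m}$, and
\[
\tau_x(Y_\partial^N)=\theta^{lN}\chi_K(q^{2N}x,q).
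\]

In the ball, $\partial$ becomes the long knot $K$ with its Seifert framing. By~\eqref{eq:good}, the element $Y_\partial^N$ is the $N$-cable of $\partial$, with all states $+$ at one end and all states $-$ at the other, times a power of $A$ that depends only on $N$. These states select the summand of dimension $N+1$ in the $N$-th tensor power of the fundamental representation. So $\ev(Y_\partial^N)$ is $J_N(K)$ times its value for the unknot. That value is $1$, because $Y_\partial=1$ in the disc by (a). Lemma~\ref{lem:unique} now gives
\[
J_N(K)=\theta^{lN}\,\chi_K(q^{2N+2},q)\big/\chi_K(q^2,q).
\]
The denominator is invertible by Lemma~\ref{lem:rational}.

It remains to find $\theta^l$. The polynomial $\det(1-x\phi_*)$ is palindromic of degree $2g$, so its logarithmic derivative at $1$ is $g$. By Lemma~\ref{lem:rational} we get $\chi_K(q^4,q)/\chi_K(q^2,q)\equiv q^{-2g}$ modulo $\hbar^2$. The Jones polynomial satisfies $J_1(K)\equiv1$ modulo $\hbar^2$. As $\theta^l$ is a root of unity times a power of $A$, it follows that $\theta^l=q^{2g}$. So $c_Kx^g\chi_K(x,q)$ satisfies~\eqref{eq:MMR}, and by Lemma~\ref{lem:rational} and uniqueness it equals $R_K$.
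\end{proof}

\begin{cor}
The homology $\cH(K)$ determines all colored Jones polynomials of $K$. If $F_K$ exists, then $\chi_K(x,q)$ is the series $F_K/(x^{1/2}-x^{-1/2})$ divided by its term of lowest degree in $x$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:rational}, $1/\chi_K(x,1)$ is a polynomial of degree $2g$. So $\chi_K$ determines $g$, and hence $c_K$ and $R_K$. The second statement holds because $\chi_K$ has constant term $1$.
\end{proof}

\begin{exe}
Let $Z$ consist of $b=\{1,3\}$ and $a=\{2,4\}$, and slide the point $1$ over $a$. The new cut system has the same diagram. It is $\phi(Z)$, where $\phi$ is the monodromy of a trefoil. Put $h=e_3-e_1$. By~\eqref{eq:K0slide}, the diagonal entry of $\phi$ at $P_{ie_1+ke_2}$ vanishes for $i>k$. For $i\le k$ it is
\[
(-q)^{i-k}\,q^{k(i+2k)}\qbin{k}{i}\,z^{-kh},\qquad\text{and}\qquad\tr(z^{-kh})=(-q)^kq^{-2k^2}.
\]
So~\eqref{eq:lefschetz} gives the familiar series
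\[
\chi_K(x,q)=\sum_{0\le i\le k}(-1)^iq^{i(k+1)}\qbin{k}{i}x^{k+i}=\sum_{k\ge0}x^k\prod_{l=1}^k(1-q^{2l}x).
\]
We have $(1-x)\chi_K=1-q^2x^2-q^4x^3+\cdots$, in agreement with the series of the trefoil in~\cite{GM}.
\end{exe}

\begin{thebibliography}{99}

\bibitem{ADLSZ} M.~Aganagic, I.~Danilenko, Y.~Li, V.~Shende and P.~Zhou, \emph{Quiver Hecke algebras from Floer homology in Coulomb branches}, arXiv:2406.04258.

\bibitem{Be} A.~J.~Bene, \emph{A chord diagrammatic presentation of the mapping class group of a once bordered surface}, Geom. Dedicata 144 (2010), arXiv:0802.2747.

\bibitem{BPS} C.~Blanchet, M.~Palmer and A.~Shaukat, \emph{Heisenberg homology on surface configurations}, arXiv:2109.00515.

\bibitem{CEL} S.~Chauhan, T.~Ekholm and P.~Longhi, \emph{Open strings on knot complements}, arXiv:2601.22922.

\bibitem{CL} F.~Costantino and T.~T.~Q.~L\^e, \emph{Stated skein algebras of surfaces}, J. Eur. Math. Soc. 24 (2022), arXiv:1907.11400.

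\bibitem{DM} M.~De Renzi and J.~Martel, \emph{Homological model for quantum representations of mapping class groups}, arXiv:2212.10940.

\bibitem{DN} B.~Dupont and G.~Naisse, \emph{Categorification of infinite-dimensional $\mathfrak{sl}_2$-modules and braid group 2-actions I: tensor products}, arXiv:2103.14760.

\bibitem{Gu} P.~Guicardi, \emph{On diagrammatic categorification of Verma modules I: braiding}, arXiv:2609.10941.

\bibitem{GM} S.~Gukov and C.~Manolescu, \emph{A two-variable series for knot complements}, Quantum Topol. 12 (2021), 1--109.

\bibitem{GPPV} S.~Gukov, D.~Pei, P.~Putrov and C.~Vafa, \emph{BPS spectra and 3-manifold invariants}, J. Knot Theory Ramifications 29 (2020).

\bibitem{HKK} F.~Haiden, L.~Katzarkov and M.~Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).

\bibitem{HL} V.~Huynh and T.~T.~Q.~L\^e, \emph{On the colored Jones polynomial and the Kashaev invariant}, J. Math. Sci. 146 (2007).

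\bibitem{JLSS} D.~Jordan, I.~Le, G.~Schrader and A.~Shapiro, \emph{Quantum decorated character stacks}, arXiv:2102.12283.

\bibitem{KK} B.~Kostant and S.~Kumar, \emph{The nil Hecke ring and cohomology of $G/P$ for a Kac--Moody group $G$}, Adv. Math. 62 (1986).

\bibitem{Le} T.~T.~Q.~L\^e, \emph{Triangular decomposition of skein algebras}, Quantum Topol. 9 (2018).

\bibitem{LOT1} R.~Lipshitz, P.~Ozsv\'ath and D.~Thurston, \emph{Bordered Heegaard Floer homology}, Mem. Amer. Math. Soc. 254 (2018).

\bibitem{LOT2} R.~Lipshitz, P.~Ozsv\'ath and D.~Thurston, \emph{Bimodules in bordered Heegaard Floer homology}, Geom. Topol. 19 (2015).

\bibitem{MR} A.~Manion and R.~Rouquier, \emph{Higher representations and cornered Heegaard Floer homology}, arXiv:2009.09627.

\bibitem{NV1} G.~Naisse and P.~Vaz, \emph{An approach to categorification of Verma modules}, Proc. Lond. Math. Soc. 117 (2018), arXiv:1603.01555.

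\bibitem{NV2} G.~Naisse and P.~Vaz, \emph{2-Verma modules}, J. Reine Angew. Math. 782 (2022), arXiv:1710.06293.

\bibitem{OSSS} P.~Orland, L.~San Mart\'in Su\'arez, T.~Saunders-A'Court and J.~Svoboda, \emph{Quantum invariants and fiberedness}, arXiv:2512.23700.

\bibitem{P1} S.~Park, \emph{Large color $R$-matrix for knot complements and strange identities}, J. Knot Theory Ramifications 29 (2020).

\bibitem{P2} S.~Park, \emph{Inverted state sums, inverted Habiro series, and indefinite theta functions}, arXiv:2106.03942.

\bibitem{P3} S.~Park, \emph{Flow loops and quantum groups}, arXiv:2605.21382.

\bibitem{Ro} L.~Rozansky, \emph{The universal $R$-matrix, Burau representation, and the Melvin--Morton expansion of the colored Jones polynomial}, Adv. Math. 134 (1998).

\bibitem{We} B.~Webster, \emph{Knot invariants and higher representation theory}, Mem. Amer. Math. Soc. 250 (2017).

\end{thebibliography}

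\end{document}
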